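\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A nonlinear Rellich theorem]{A nonlinear Rellich theorem and the energy critical Schr\"odinger equation on exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of all $H^1$ solutions to the defocusing quintic Schr\"odinger equation outside a non-trapping obstacle of finite type in $\R^3$, in the presence of a generic Schwartz potential. After subtraction of a free wave, every solution converges in the energy norm to a set of standing waves. If the potential is small or nonnegative, every solution scatters. The generic set of potentials does not depend on the obstacle, and no convexity, star-shapedness or symmetry is assumed. In place of a Morawetz inequality we use a nonlinear Rellich theorem, which concerns solutions defined near infinity and requires no boundary condition.
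\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\R^3\setminus\mathcal K$ be connected, where $\mathcal K$ is compact with smooth boundary, and let $u(t,x)$ solve
\begin{equation}\label{nls}
(i\p_t+\Delta)u=Vu+F(u)\,,\qquad F(u)=|u|^4u\,,
\end{equation}
with Dirichlet conditions and $u(0)\in H^1_0(\Omega)$. The potential $V$ belongs to the space $\Sc$ of real Schwartz functions on $\R^3$. The mass $\|u\|_{L^2}^2$ and the energy
$$
E(u)=\int \tfrac12|\nabla u|^2+\tfrac12V|u|^2+\tfrac16|u|^6\,dx
$$
are conserved. We call $\mathcal K$ \emph{admissible} if it is non-trapping and no line has contact of infinite order with $\p\mathcal K$. The second condition is automatic for analytic boundaries, and $\mathcal K=\emptyset$ is allowed.

Consider first $V=0$. On $\R^3$ all finite energy solutions are global and scatter, by the theorem of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}. Outside a non-trapping obstacle this was shown for small data by Ivanovici and Planchon \cite{IP}, and by Blair, Smith, and Sogge \cite{BSS}, whose $L^4_tL^\infty_x$ estimate is our starting point. For large data it was shown by Killip, Visan, and Zhang \cite{KVZ} when $\mathcal K$ is strictly convex. For subcritical powers, scattering is known outside star-shaped obstacles \cite{PV,IP}.

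These large data results rest on Morawetz identities, which exclude solutions that stay near the obstacle forever. For a general non-trapping obstacle the identities have no sign; see Lafontaine and Laurent \cite{LL} for the same difficulty for the wave equation. A potential which is not repulsive has the same effect, and it may also create standing waves $e^{i\omega t}Q(x)$, where
\begin{equation}\label{sw}
-\Delta Q+VQ+|Q|^4Q+\omega Q=0\,,\qquad Q\in H^1_0(\Omega)\,,\quad \omega\ge0\,.
\end{equation}
The soliton resolution conjecture predicts that these are the only obstruction to scattering. Tao \cite{Tao1,Tao2} constructed compact attractors for subcritical equations in high dimensions, leaving open whether they consist of standing waves. Attraction to standing waves is known for small solutions under a Fermi golden rule hypothesis \cite{SW}, and for a Klein--Gordon field with a point nonlinearity \cite{KK}. For the radial quintic wave equation with a potential, see \cite{JLX}.

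Our main result treats all data and all admissible obstacles. We write $\Delta_0$ for the Laplacian on $\R^3$, and extend functions on $\Omega$ by zero.

\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\G\subset\Sc$ such that the following holds for every $V\in\G$, every admissible obstacle, and every $u(0)\in H_0^1(\Omega)$. The solution to \eqref{nls} is global, and there are $u_+\in H^1(\R^3)$ and a set $\Sigma$ of solutions to \eqref{sw}, compact in $\dot H^1$, such that
$$
\lim_{t\to\infty}\ \inf_{Q\in\Sigma}\ \bigl\|\nabla\bigl(u(t)-e^{it\Delta_0}u_+-Q\bigr)\bigr\|_{L^2}=0\,.
$$
Each $Q\in\Sigma$ has energy $E(u)-\frac12\|\nabla u_+\|_{L^2}^2$. If $-\Delta+V\ge0$, in particular if $V\ge-\frac14|x|^{-2}$, then $\Sigma=\{0\}$ and $u$ scatters in $\dot H^1$.
\end{theorem}

Thus a single potential, as small as one likes in $\Sc$, gives large data scattering outside all admissible obstacles at once. We do not prove that $0\in\G$, and scattering for $V=0$ outside a general non-trapping obstacle remains open. Nor do we prove that a nontrivial $\Sigma$ is a single orbit.

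The key new step is a statement about solutions near infinity. Rellich's theorem says that a linear wave which does not radiate has no positive energy component. We call $h\in L^\infty(\R)$ \emph{one-sided} if
$$
\int h(t)\,\check\gamma(t)\,dt=0\quad\text{for all }\gamma\in C_c^\infty(0,\infty)\,,\qquad \check\gamma(t)=\int\gamma(E)e^{iEt}\,dE\,,
$$
and we call $u(t,x)$ one-sided if each $u(\cdot,x)$ is. Let $D\subset\R^3$ be open and connected, with bounded complement. A solution to \eqref{nls} on $\R\times D$ is \emph{localized} if, for some $M$ with $\{|x|>M\}\subset D$, it extends holomorphically in $t$ to $|\Im t|<1/M$ with $|u|\le M$, and
\begin{equation}\label{decay}
|\p_t^j\p_x^\alpha u|\le M|x|^{-\frac43-2j-|\alpha|}\,,\qquad t\in\R\,,\ |x|>M\,,\ j\le2\,,\ |\alpha|\le4\,.
\end{equation}
No boundary condition is imposed.

\begin{theorem}\label{rellich}
There is a dense $G_\delta$ set $\G\subset\Sc$ such that, for $V\in\G$ and every $D$, each localized solution on $\R\times D$ is one-sided, and $|u(t,x)|$ is independent of $t$.
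\end{theorem}

The proof perturbs $V$ far from the origin, where $u$ is small, at a high angular frequency. The perturbation converts any positive energy component of $u$ into radiation, at an angular momentum so large that neither the interior nor the nonlinearity can cancel it. That radiation destroys quasi-periodic solutions is an idea of Sigal \cite{Sig}. Detecting it by high order moments is analogous to the proof that corners scatter \cite{BPS}.

The paper is organized as follows. In Section 2 we reduce Theorem \ref{rellich} to two propositions, which are proved in Sections 3 and 4. Sections 5 and 6 contain the application to Theorem \ref{main}. We write $X\lesssim Y$ for $X\le CY$, and $L^pL^q$ for $L^p_tL^q_x$.

\section{Preliminary reductions}

Each point of $D$ lies in a connected subset of $D$ which is the union of $\{|x|>M\}$ and finitely many rational balls. By Baire's theorem it therefore suffices to find $\G$ for a fixed integer $M$ and a fixed $D$. Let $\A(V)$ be the corresponding set of localized solutions, with the topology of locally uniform convergence on $\R\times D$. Its elements are smooth, by Cauchy's inequalities in $t$ and elliptic regularity in $x$.

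\begin{proposition}\label{far}
Let $V_1$ be a real polynomial times $e^{-|x|^2}$. There is a sequence $q_m\to0$ in $\Sc$ such that, if $u_m\in\A(V_1+q_m)$, then each limit point of $u_m$ is one-sided.
\end{proposition}

\begin{proposition}\label{near}
Let $V\in\Sc$, $x_0\in D$, and $k\ge0$. There are real smooth $q_m$, supported in a fixed ball and tending to $0$ in $C^k$, with the following property. If $u_m\in\A(V+q_m)$ are one-sided and $u$ is a limit point, then $|u|^{4j}u(\cdot,x_0)$ is one-sided for all $j\ge0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{rellich}]
If $V_n\to V$ and $u_n\in\A(V_n)$, then by interior elliptic estimates a subsequence converges to an element of $\A(V)$. Thus $V\mapsto\A(V)\ni0$ is compact valued and upper semicontinuous. By Fort's theorem \cite{Fort}, such a map on a complete metric space is lower semicontinuous on a dense $G_\delta$ set $\G$.

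Fix $V\in\G$, $u\in\A(V)$, and a closed neighborhood $\mathcal C$ of $u$. There is an open set $\mathcal U\ni V$ such that $\A(V')$ meets $\mathcal C$ for all $V'\in\mathcal U$. Since Hermite expansions converge in $\Sc$, we may apply Proposition \ref{far} with $V_1\in\mathcal U$, so $\mathcal C$ contains a one-sided function bounded by $M$. One-sidedness is preserved by bounded pointwise limits, and $\mathcal C$ is arbitrary. Hence all elements of $\A(V)$ are one-sided when $V\in\G$.

Approximating $V'$ by elements of $\G$, we see that $\A(V')\cap\mathcal C$ contains a one-sided solution for every $V'\in\mathcal U$. For $k$ large, the potentials $V+q_m$ of Proposition \ref{near} eventually lie in $\mathcal U$. Shrinking $\mathcal C$ again, we conclude that $|u|^{4j}u$ is one-sided for all $j$.

By the Weierstrass theorem, $\Phi(|u|^4)u$ is one-sided for every continuous $\Phi$. If $|u(\cdot,x_0)|$ were not constant, we could choose $\Phi$ so that this function vanishes on a time interval but not identically. This is impossible, since a one-sided function is the boundary value of a bounded holomorphic function in a half-plane.
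\end{proof}

\section{Angular decomposition}

In this section we prove Proposition \ref{far}. We write $r=|x|$, and let $z_l(t,r)$ be the component of $z(t,x)$ in the spherical harmonics of degree $l$, normed by $L^2(\mathbb S^2)$. A \emph{box} is a set $B=\{|t-t_0|\le R^2,\ R\le r\le2R\}$ with $R\ge\frac18$, equipped with the measures $dt/R^2$ and $dr/r$. Set
\begin{align*}
N(y)&=\sup_B\Bigl(\|(y,\p_ty)\|_{L^2L^\infty(B)}+\|y\|_{L^\infty L^2(B)}+R^{-\frac38}\|y\|_{L^\infty L^8(B)}\Bigr)\,,\\
N'(y)&=\sup_B\Bigl(\|(y,\p_ty)\|_{L^2L^2(B)}+\|y\|_{L^\infty L^1(B)}\Bigr)\,.
\end{align*}
Placing four undifferentiated factors in $L^\infty L^8$, we have for scalar functions
\begin{equation}\label{holder}
N'(r^{-\frac32}y_1\cdots y_5)\lesssim N(y_1)\cdots N(y_5)\,.
\end{equation}
We fix $a=\frac{19}{20}$, so that $5a-\frac32=\frac{13}4$.

\begin{lemma}\label{carleman}
Suppose that $z$ is smooth, vanishes for $r\le\frac14$, and satisfies the bounds \eqref{decay} for all $x$ with some constant. Let $f=(i\p_t+\Delta_0)z$. Then uniformly for real $k$ and integers $l$ with $1\le k\le l$,
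$$
N(r^{k+a}z_l)\lesssim l^{-\frac14}\Lambda\,,\qquad \Lambda=\sup_B\|r^{k+3}(f_l,\p_tf_l)\|_{L^2L^2(B)}\,.
$$
\end{lemma}

\begin{proof}
We may take $t_0=0$. Let $s=\log r$, $\mu=l+\frac12$, and $\beta=k+a-\frac12$. Then $v=r^{\frac12}z_l$ and $g=r^{\frac52}f_l$ satisfy $v_{ss}-\mu^2v+ie^{2s}v_t=g$. For a weight $\phi(t,s)$, put $w=e^\phi v$ and $p=\phi_s$, so that
$$
e^\phi g=w_{ss}-2pw_s+(p^2-p_s-\mu^2)w+ie^{2s}(w_t-\phi_tw)\,.
$$
We pair this with $-(w_s+w)$ in $L^2(dt\,ds)$. The term in $w_t$ drops out, since $e^{2s}(\p_s+1)$ is skew-adjoint and commutes with $i\p_t$. This leaves
\begin{multline}\label{ident}
-\Re\la e^\phi g,w_s+w\ra=\iint(1+2p)|w_s|^2+\bigl(\mu^2-p^2+pp_s-\tfrac12p_{ss}\bigr)|w|^2\\
+O\Bigl(\iint e^{2s}|\phi_t|\,|w|\,|w_s|\Bigr)\,.
\end{multline}

Let $\e$ be a small absolute constant, and take $\phi=\phi_S(s)-\chi(\log|t|-2s)$. Here $\phi_S=(\beta-1)s$ for $s\le S$, and $\phi_S'$ is nonincreasing and eventually equals $-\frac13$. The function $\chi$ vanishes on $(-\infty,1/\e]$, and $0\le\chi'\le\frac{51}{100}$, with equality on the right for large arguments. The second and third derivatives of $\phi_S$ and $\chi$ are bounded by $\e$. Since $v=O(e^{-5s/6})$, with corresponding bounds on its derivatives, the integrations by parts are justified for each finite $S$.

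We have $-\frac13\le p\le\beta+\frac2{100}\le\mu-\frac3{100}$, and $|p_s|+|p_{ss}|+e^{2s}|\phi_t|\lesssim\e$. Thus $\mu^2-p^2\gtrsim\mu$, and \eqref{ident} gives
$$
\iint(1+|p|)|w_s|^2+(\mu^2-p^2)|w|^2\lesssim\iint\frac{|e^\phi g|^2}{1+|p|}\,.
$$
The function $G=e^{\beta s}g$ has norm $\lesssim R^{a-1}\Lambda$ on each box. Summing over dyadic $R$ and $t_0\in R^2\mathbb Z$ yields
$$
\iint e^{-2s-2\chi}|G|^2\,dt\,ds\lesssim\Lambda^2\sum_RR^{2a-2}\sum_j\la j\ra^{-\frac{51}{50}}\lesssim\Lambda^2\,.
$$
We may therefore let $S\to\infty$. In the limit $1+|p|\approx k$, and $\mu^2-p^2\gtrsim l(l-k+1)\ge l^2/k$. It follows that $y=e^{\beta s}v=r^{k+a}z_l$ satisfies, on every box,
$$
\|y\|_{L^2L^2}\lesssim\Lambda/l\,,\qquad\|y_s\|_{L^2L^2}\lesssim\Lambda/k\,,
$$
and the same holds for $\p_ty$. In particular $\|(y,\p_ty)\|_{L^2L^\infty}\lesssim l^{-\frac12}\Lambda$. Next, for a cutoff $\theta(s)$,
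$$
\tfrac12\p_t\int\theta e^{2s}|y|^2\,ds=\Im\int\theta G\bar y+(\theta'+2\beta\theta)y_s\bar y\,ds\,,
$$
whence $\|y\|_{L^\infty L^2}\lesssim l^{-\frac12}\Lambda$. Sobolev embedding on unit time intervals gives $\|y_s\|_{L^\infty L^2}\lesssim R\Lambda$. Finally, $\|y\|_{L^8}\lesssim\|y\|_{L^2}^{5/8}\|y\|_{H^1}^{3/8}\lesssim l^{-\frac5{16}}R^{\frac38}\Lambda$.
\end{proof}

We now define the perturbation. Fix a nonzero $\chi\in C_c^\infty(2,3)$. For $d\ge1$ choose an integer $0\le n_d\le d$ and an orthonormal pair $(e_1^d,e_2^d)$ in $\R^3$, so that for each $n$ the pairs with $n_d=n$ are dense. Let $Z^d_l$ be the positive multiple of $(\omega\cdot(e^d_1+ie^d_2))^l$ of unit norm in $L^2(\mathbb S^2)$. For a small constant $\eta$, set
$$
q=\eta\sum_{d\ge1}2^{-d}(dm)^{-2}\,\chi(r)(r/3)^{n_d}\,r^{-dm}\,\Re Z^d_{dm}\,,\qquad q_m(x)=\rho^{-2}q(x/\rho)\,.
$$
Because of the factor $r^{-dm}$, we have $q_m\to0$ in $\Sc$ for any fixed $\rho$. We take $\rho>4M$ so large that $M\rho^{-\frac56}\le\eta$, and that $W(x)=\rho^2V_1(\rho x)$, which has finitely many components $W_l$, satisfies
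$$
\sum_l(1+l)^3\sup_{r\ge1/4}r^3(1+r^l)|W_l|\le\eta\,.
$$

Let $u_m\in\A(V_1+q_m)$, and put $z=\kappa U$, where $U=\rho^{\frac12}u_m(\rho^2t,\rho x)$, and $\kappa(r)$ vanishes for $r\le\frac13$ and equals $1$ for $r\ge\frac12$. Then $z$ satisfies \eqref{decay} with constant $C\eta$, and
$$
(i\p_t+\Delta_0)z=f=F(z)+Wz+qz+e\,,
$$
where $e=[\Delta,\kappa]U+(\kappa-\kappa^5)F(U)$ is supported in $r\le\frac12$. For $1\le L\le\infty$ let $\omega_l^L=1+r^{\min(l,L)}$, and define
$$
\|z\|_L=\sum_{l\ge0}(1+l)^{\frac94}N(r^a\omega^L_lz_l)\,,\qquad
[f]_L=\sum_{l\ge1}l^2\sup_B\|r^3\omega_l^L(f_l,\p_tf_l)\|_{L^2L^2(B)}\,.
$$

A product of spherical harmonics $Y_i$ of degrees $l_1\ge l_2\ge\cdots$ has at most $C\prod_{i\ge2}(1+l_i)$ components. Each has degree $l\le\sum l_i$, so that $\omega^L_l\lesssim\prod\omega^L_{l_i}$, and each has norm $\lesssim\|Y_1\|\prod_{i\ge2}(1+l_i)^{\frac12}\|Y_i\|$. Sums weighted by $(1+l)^\sigma\omega_l^L$ are therefore submultiplicative for $\sigma\ge\frac32$. Together with \eqref{holder} this gives, uniformly in $L$ and $m$,
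\begin{align}
\sum_l(1+l)^{\frac94}N'\bigl(r^{\frac{13}4}\omega_l^L(F(z)+Wz)_l\bigr)&\lesssim\|z\|_L^5+\eta\|z\|_L\,,\label{prod}\\
\sum_l(1+l)^2N'\bigl(r^{\frac{13}4}\omega_l^L(qz)_l\bigr)&\lesssim\eta\sum_l(1+l)^2N(r^a\omega_l^Lz_l)\,.\label{prodq}
\end{align}

\begin{lemma}\label{bound}
For $\eta$ small, $\|z\|_\infty\lesssim\eta$ uniformly over large $m$.
\end{lemma}

\begin{proof}
The bounds \eqref{decay} control $z_0$, and give $[e]_\infty+[f]_1\lesssim\eta$. Lemma \ref{carleman}, with $k=1$ and $k=\min(l,L)$, then yields $\|z\|_L\lesssim\eta+[f]_L$. Since $\omega_l^{L+1/4}\lesssim r^{\frac14}\omega_l^L$, the estimates \eqref{prod} and \eqref{prodq} imply
$$
\|z\|_{L+\frac14}\le C\bigl(\eta+\eta\|z\|_L+\|z\|_L^5\bigr)\,,\qquad\|z\|_1\le C\eta\,.
$$
By induction $\|z\|_L\le2C\eta$ for $L=1,\frac54,\dots$, and we let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{far}]
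We may assume that $u_m\to u$. Fix $\gamma\in C_c^\infty(0,\infty)$, and set
$$
\Psi_l(t,r)=r^l\int\gamma(E)e^{iEt}J_l(\sqrt E\,r)\,dE\,,\qquad J_l(\zeta)=c_l\int_{-1}^1e^{i\zeta\tau}(1-\tau^2)^l\,d\tau\,,
$$
where $J_l(0)=1$. Integration by parts in $\tau$ shows that $(\zeta\p_\zeta)^nJ_l$ is bounded for $n\le2$, uniformly in $l\ge2$. Hence $|\Psi_l|\lesssim r^l\la t\ra^{-2}$. Also, $r^{-l}\Psi_l\to\check\gamma(t)$ locally uniformly as $l\to\infty$.

Since $\zeta^lJ_l(\zeta)$ is a multiple of the spherical Bessel function, $\Psi_l$ solves the transposed equation in degree $l$, and Green's formula gives
\begin{equation}\label{moment}
\iint f_l\,\Psi_l\,r^2\,dr\,dt=0\,.
\end{equation}
To see that the boundary terms at $r=R$ vanish in the limit, we integrate by parts once in $t$. For fixed $l$, the primitives of $\Psi_l$ and $\p_r\Psi_l$ are bounded in $L^1_t$ uniformly in $R$, while $\p_tz$ and $\p_t\p_rz$ are $O(R^{-10/3})$.

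Fix $d\ge1$ and $j\in\mathbb Z$, and take $l=dm+j$. By \eqref{prod} and Lemma \ref{bound}, the contribution of $F(z)+Wz$ to \eqref{moment} is $O(m^{-9/4})$; the sum over dyadic radii converges since $\frac{13}4>3$. The contribution of $e$ is $O(2^{-l})$. The terms of $q$ with index other than $d$ involve only the components $z_k$ with $k\ge m-|j|$. Applying \eqref{prodq} to that part of $z$, we see that they contribute $O(m^{-2}m^{-1/4})$.

The remaining term has the coefficient $m^{-2}$. We multiply \eqref{moment} by $m^2$, pair with $Z^d_l$, and let $m\to\infty$. The measures $(\Re Z^d_{dm})\overline{Z^d_{dm+j}}\,d\omega$ converge to $e^{-ij\theta}d\theta/4\pi$ on the circle $\omega=e_1^d\cos\theta+e_2^d\sin\theta$. With $G(x)=\int u(\rho^2t,\rho x)\check\gamma(t)\,dt$, we obtain
$$
\iint\chi(r)\,r^{n_d+j+2}e^{-ij\theta}\,G(re^d_1\cos\theta+re^d_2\sin\theta)\,d\theta\,dr=0\,.
$$
As this holds for all $d$ and $j$, the function $G$ vanishes where $\chi(r)\ne0$.

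To conclude, write $t+i\tau$ for the complex time variable, and let $\tilde u$ be the holomorphic extension of $\bar u$. Then
$$
(\p_t^2+\p_\tau^2+\Delta)u=-i\p_tu+V_1u+u^3\tilde u^2\,,
$$
and $\tilde u$ satisfies a similar equation. This is an analytic elliptic system, so $u$ is analytic in $x\in D$, with local bounds depending on $u$ only through $M$; see \cite{Mor}. Hence $G$ is analytic, and vanishes identically since $D$ is connected. Thus $u$ is one-sided.
\end{proof}

\section{Local perturbations}

In this section we prove Proposition \ref{near}. We take $x_0=0$ and write $x=(x_1,x')$. Let $K=k+4$, let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and for large $m$ introduce a new variable $y$ by
$$
x_1=\int_0^y\varphi^2\,,\qquad\varphi(y)=\bigl(1+my^K\chi(my)\bigr)^{\frac14}\,.
$$
With $\chi_0\in C_c^\infty(\R^3)$ equal to $1$ near $0$, set
$$
q_m=\chi_0(x)\bigl(\varphi^{-1}\p_{x_1}^2\varphi+V(y,x')-V(x_1,x')\bigr)\,.
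$$
Since $\|\varphi-1\|_{C^{K-2}}\lesssim1/m$, we have $q_m\to0$ in $C^k$. Moreover each $\p_{x'}^\alpha q_m$ is bounded uniformly in $m$. Differentiating the equation in $(t,x')$, and applying interior gradient estimates for $\Delta$ inductively in $|\alpha|$, we find that
\begin{equation}\label{tang}
\sup_m\sup_t\,\bigl|\p_t^j\p_{x'}^\alpha(u_m,\p_{x_1}u_m)(t,0)\bigr|<\infty\quad\text{for all }j,\alpha\,.
\end{equation}

Write $u_m=\varphi w$. Then $\p_{x_1}^2u_m-(\p_{x_1}^2\varphi)w=\varphi^{-3}w_{yy}$, so near the origin
$$
w_{yy}=\varphi^8F(w)+\varphi^4\bigl(V(y,x')-i\p_t-\Delta_{x'}\bigr)w\,.
$$
Setting $y=\e Y$ with $\e=m^{-1/(K+1)}$, we have near $Y=0$
$$
w_{YY}=(\e+Y^K)^2F(w)+\e(\e+Y^K)\bigl(V(\e Y,x')-i\p_t-\Delta_{x'}\bigr)w\,,
$$
with Cauchy data $(u_m,\e\p_{x_1}u_m)$. Each Taylor coefficient of $w$ in $Y$ at $x=0$ is therefore a fixed polynomial in $\e$, the quantities in \eqref{tang}, and their conjugates. It is also one-sided, since $\varphi$ is independent of $t$. Along the given subsequence, these coefficients converge boundedly to those of the solution to
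$$
w_{YY}=Y^{2K}F(w)\,,\qquad w|_{Y=0}=u(t,0)\,,\quad w_Y|_{Y=0}=0\,.
$$
That solution is $\sum_jb_j|u|^{4j}u\,Y^{j(2K+2)}$, where all $b_j>0$ by induction. This proves the proposition.\qed

\section{Applications to exterior domains: global bounds}

From now on $\mathcal K$ is admissible, $\Delta$ is the Dirichlet Laplacian, and $V\in\Sc$ is arbitrary. We fix $\psi\in C_c^\infty(\R^3)$ equal to $1$ near $\mathcal K$. We let $P_N$, $N=1,2,4,\dots$, be a Littlewood--Paley decomposition for $\sqrt{-\Delta}$, and set $I_j=[j,j+1]$.

\begin{proposition}\label{global}
Each $H^1_0$ solution to \eqref{nls} is global, and
$$
\sup_j\|u\|_{L^4(I_j;L^\infty)}<\infty\,,\qquad\lim_{N\to\infty}\sup_{j\ge0}\|P_{>N}u\|_{L^4(I_j;L^\infty)}=0\,.
$$
\end{proposition}

We use three linear estimates. First, if $(i\p_t+\Delta)u=f$, then by \cite[Theorem 1.1 and \S5]{BSS},
\begin{multline}\label{stz}
\|u\|_{L^4L^\infty}+\bigl\|\sup_NN^{\frac16}\|P_Nu\|_{L^\infty}\bigr\|_{L^3_t}+\Bigl(\sum_NN^3\|P_Nu\|^4_{L^4L^4}\Bigr)^{\frac14}\\
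\lesssim\|u(t_0)\|_{H^1}+\|f\|_{L^1H^1}\,.
\end{multline}
As in \cite{BSS}, this gives unique local solutions in $CH^1_0\cap L^4L^\infty$, which continue as long as the $L^4L^\infty$ norm is finite. The conservation laws bound them in $H^1$.

Second, $e^{it\Delta}$ maps $H^s$ to $L^2(\R;H^{s+1/2}_{\rm loc})$ for $0\le s\le1$, by \cite{BGT}. Consequently, linear solutions satisfy, for all $x_0$ and $\ell$,
\begin{equation}\label{smooth}
\int\!\!\int_{|x-x_0|<\ell}|\nabla v|^2\,dx\,dt\lesssim\ell\,\|v(0)\|_{L^2}\|v(0)\|_{H^1}\,.
\end{equation}
This is the Morawetz identity with weight $(\ell^2+|x-x_0|^2)^{\frac12}$. Its boundary term is at most $C\|\p_\nu v\|^2_{L^2(\R\times\p\Omega)}$, which is controlled by local smoothing with $s=\frac12$; see \cite{PV}.

Third, for $\beta\in C_c^\infty(0,\infty)$, $R,N\ge1$, and every $A$,
\begin{equation}\label{locdecay}
\bigl\|1_{|x|<R}\,e^{it\Delta}\beta(\sqrt{-\Delta}/N)\,1_{|x|<R}\bigr\|_{L^2\to L^2}\lesssim(N^2|t|)^{-A}\,,\qquad|t|\ge CR/N\,.
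\end{equation}
Indeed, by \cite{MS,Mel} and Lax--Phillips theory \cite{LP}, the operator $1_{|x|<R}\cos(s\sqrt{-\Delta})1_{|x|<R}$ and each of its $s$ derivatives is $O(e^{-c|s|})$ for $|s|\ge C'R$, uniformly in $R$. One obtains \eqref{locdecay} by writing the multiplier as a superposition of cosines and integrating by parts.

We also use the theorem of \cite{CKSTT}: finite energy solutions to $(i\p_t+\Delta_0)U=F(U)$ on $\R^3$ are global, scatter in $\dot H^1$, and satisfy $\|U\|_{L^4L^\infty}\le C(E)$. By odd reflection the same is true on a half-space.

Let $h=h_n\to0$ and $x_n\in\Omega$. After passing to a subsequence, $(\Omega-x_n)/h$ converges to $\Omega_\infty$, which is $\R^3$ or a half-space. For $g\in C_c^\infty(\Omega_\infty)$ put
$$
g_n=h^{-\frac12}g\bigl((x-x_n)/h\bigr)\,,\qquad v_n(t)=e^{it\Delta}g_n\,,\qquad\text{so that }\|v_n\|_{H^k}\lesssim h^{1-k}\,.
$$
On times of order $h^2$, the rescaled $v_n$ converge weakly to the linear solution on $\Omega_\infty$, hence strongly in $\dot H^1$ by conservation of the norm. The next lemma concerns longer times. Its last case uses an observation of Jao \cite{Jao}, that rays of different speeds cannot refocus together.

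\begin{lemma}\label{extinct}
If $|s_n|/h^2\to\infty$, then $h^{\frac32}\|\nabla v_n(s_n)\|_{L^\infty}\to0$. If $|x_n|\to\infty$, then $\sup_t\|\nabla(v_n(t)-e^{it\Delta_0}g_n)\|_{L^2}\to0$.
\end{lemma}

\begin{proof}
If $|x_n|\to\infty$, stationary phase shows that $[\Delta,\psi]e^{it\Delta_0}g_n$ is $O(h|x_n|^{-1/2})$ in $L^1L^2$, and that $\psi e^{it\Delta_0}g_n$ is negligible. So $v_n-(1-\psi)e^{it\Delta_0}g_n$ is $o(h)$ in $L^\infty L^2$. Both assertions follow in this case by interpolation.

In general it suffices to show, for any $y_n$, that each weak limit $\phi\in L^2$ of $h^{\frac12}v_n(s_n,y_n+h\,\cdot)$ is zero. Tested against a bump function, this statement is symmetric in $x_n$ and $y_n$. We may thus assume that $x_n\to x$, $y_n\to y$, $s_n>0$, and $\tau_n=s_n/h\to\tau\in[0,\infty]$. If $\tau=\infty$, we apply \eqref{locdecay}.

Suppose that $\tau=0$. Choose uniformly smooth, compactly supported vector fields $X_n$ tangent to $\p\Omega$, with $e_n=X_n(x_n)$ of unit length, and let $J=e_n\cdot(\,\cdot-x_n)+2itX_n$. Then $Jv_n$ satisfies Dirichlet conditions, and
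$$
(i\p_t+\Delta)Jv_n=2(e_n\cdot\nabla-X_n)v_n+2it[\Delta,X_n]v_n\,.
$$
Commuting with the coordinate functions gives $\||\cdot-x_n|\nabla^kv_n\|_{L^2}\lesssim h^{1-k}(h+t/h)$ for $k=0,1$. Hence $\|Jv_n(s_n)\|_{L^2}\lesssim h(h+\tau_n^2)=o(h\tau_n)$. If $|y_n-x_n|/\tau_n\to\infty$, the case $k=0$ shows that $\phi=0$. Otherwise we divide by $\tau_n$ and pass to the limit, obtaining $(c+2ie\cdot\nabla)\phi=0$ with $c\in\R$. Here $e$ is a unit vector, tangent to the limit boundary if there is one. Then $|\phi|$ is constant on lines, so $\phi=0$.

Suppose that $0<\tau<\infty$. By admissibility the generalized geodesic flow is well defined and continuous \cite{MS}. Let $Z$ be the set of $\xi$ such that the ray leaving $x$ with velocity $2\xi$ is at $y$ at time $\tau$. A ray visits $y$ at a discrete set of times, so $Z\cup\{0\}$ is closed and has measure zero. Up to a small error in $L^2$, we may thus assume that $g$, or its odd extension, has smooth Fourier transform compactly supported away from $Z\cup\{0\}$, and away from the tangent plane if $x\in\p\Omega$. The corresponding rays start transversally to the boundary. By reflected geometrical optics, for small $\tau_0$ the function $v_n(h\tau_0)$ is microlocalized at interior points of these rays. The semiclassical form of the Melrose--Sj\"ostrand theorem \cite{MS,Leb} states that its mass is then transported along the generalized rays. So the normalized mass near $y$ at time $s_n$ tends to $0$, and $\phi=0$.
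\end{proof}

\begin{lemma}\label{cover}
Let $u$ solve \eqref{nls} on $I$, with $\|u\|_{L^\infty H^1}\le A$ and $|I|+\|u\|_{L^4L^\infty}\le S$. For $0<\eta<1$ there are at most $C(A,S,\eta)$ cubes $Q_j=\{|t-t_j|\le N_j^{-2},\ |x-x_j|\le N_j^{-1}\}$, with $t_j\in I$, $N_j^2|I|\ge\eta$, and $|P_{N_j}u(t_j,x_j)|\ge\eta N_j^{\frac12}$, such that
$$
|u|\le C(A)\sum_jN_j^{\frac12}1_{Q_j}+\varrho(t)\,,\qquad\|\varrho\|_{L^4(I)}\le C(A,S)\,\eta^{\frac14}\,.
$$
\end{lemma}

\begin{proof}
The $H^1$ bound and the equation give
\begin{equation}\label{lip}
|P_Nu|+N^{-1}|\nabla P_Nu|+N^{-2}|\p_tP_Nu|\le C(A)N^{\frac12}\,.
\end{equation}
The frequencies with $N^2|I|<\eta$ may thus be included in $\varrho$. For each other $N$, we cover $\{|P_Nu|\ge\eta N^{\frac12}\}$ by cubes centered at a maximal separated subset. By \eqref{lip} and the $L^4L^4$ bound in \eqref{stz}, the total number of cubes is bounded. Let $\varrho_1(t)$ be the supremum in \eqref{stz}. What remains of $u$ is at most
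$$
\sum_N\min\bigl(\eta N^{\frac12},N^{-\frac16}\varrho_1\bigr)\lesssim\eta^{\frac14}\varrho_1^{\frac34}\,.\qedhere
$$
\end{proof}

Now let $u_n$ satisfy the hypotheses of Lemma \ref{cover} on intervals containing $t_n$, with left endpoints $t_n-T_n$, and suppose that
\begin{equation}\label{conc}
|P_{1/h}u_n(t_n,x_n)|\ge\eta h^{-\frac12}\,,\qquad h=h_n\to0\,.
\end{equation}
A subsequence of $h^{\frac12}u_n(t_n+h^2t,x_n+hx)$ converges, weakly in $\dot H^1$ and locally uniformly in $t$, to a solution $U\in L^\infty\dot H^1_0\cap L^4L^\infty$ on $\Omega_\infty$ with $V=0$. By \cite{CKSTT}, $\|U\|_{L^4L^\infty}\le C(A)$. The kernel of $P_N$ decays rapidly on the scale $1/N$, so \eqref{lip} and Rellich compactness give
\begin{equation}\label{nontriv}
\|U(t)\|_{L^2(|x|<C)}\ge c\quad\text{for }|t|\le c\,,
\end{equation}
with constants depending only on $A$ and $\eta$.

\begin{lemma}\label{trace}
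After passing to a subsequence, there is $g$ with $\|\nabla g\|_{L^2}=1$ and
$$
\liminf_n\bigl|\la\nabla u_n(t_n-T_n),\nabla v_n(-T_n)\ra\bigr|\ge c(A,\eta)>0\,.
$$
If $T_n/h^2\to\infty$, then $g$ depends only on $U$.
\end{lemma}

\begin{proof}
Let $m_n(t)=\la\nabla u_n(t_n+t),\nabla v_n(t)\ra$. Then $m_n(h^2t)$ converges to the $\dot H^1$ pairing of $U(t)$ with the linear evolution of $g$. By \eqref{nontriv} and conservation of energy, $\|\nabla U(t)\|_{L^2}\ge c$. This settles the case that $T_n/h^2$ is bounded. Otherwise we take $g$ near the normalized scattering data of $U$ at $-\infty$. It then suffices to show that
$$
\lim_{T\to\infty}\limsup_n\int_{-T_n}^{-Th^2}|m_n'|\,dt=0\,,\qquad m_n'=-i\la\nabla(Vu_n+F(u_n)),\nabla v_n\ra\,.
$$
The term in $V$ contributes $O(h^{\frac12})$ by \eqref{smooth}. To the integral of $|u_n|^4|\nabla u_n||\nabla v_n|$ we apply Lemma \ref{cover}, with a small parameter $\eta'$. The remainder $\varrho$ contributes $O(\eta')$. Each of the boundedly many cubes contributes at most $CN_j\|\nabla v_n\|_{L^2(Q_j\cap\{t<-Th^2\})}$, with time measured from $t_n$. If $N_jh\le\e$, this is $O(\e^{\frac12})$ by \eqref{smooth}. If $N_jh>\e$, it is at most $C\e^{-\frac32}h^{\frac32}\sup_{t<-Th^2}\|\nabla v_n(t)\|_{L^\infty}$, and Lemma \ref{extinct} applies.
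\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
Let $u_n$ be solutions bounded by $A$ in $H^1$, on intervals $[0,\delta_n]$ with $\delta_n\to0$, such that $\|u_n\|^4_{L^4L^\infty}$ equals a fixed integer $J$. Global existence and the first bound follow if we show that $J\le C(A)$.

Divide $[0,\delta_n]$ into $J$ intervals on which the norm is $1$. By Lemma \ref{cover} with $\eta=\eta(A)$ small, the $j$-th interval carries parameters $(t_n^j,x_n^j,h_n^j)$ satisfying \eqref{conc}, and has length at least $\eta(h_n^j)^2$. After passing to a subsequence, call two indices equivalent if their scales are comparable and their centers stay at bounded distance on that parabolic scale. Equivalent indices have the same limit $U$ up to symmetries. By \eqref{nontriv} each contributes at least $c(A)$ to $\|U\|^4_{L^4L^\infty}$, on disjoint time intervals. So each class has at most $C(A)$ elements.

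Choose one index from each class, and let $v_n^j$ be given by Lemma \ref{trace}. The functions $v_n^j(-t_n^j)$ are asymptotically orthonormal in $\dot H^1$. This is clear if the scales separate. It follows from Lemma \ref{extinct} if the rescaled times separate, and from the strong convergence of the rescaled $v_n^j$ if only the positions do. By Bessel's inequality for $u_n(0)$ there are at most $C(A)$ classes, so $J\le C(A)$.

By the last line of the proof of Lemma \ref{cover}, the second assertion follows if we exclude \eqref{conc} for $u_n=u$ and $t_n\ge0$. Since $u\in CH^1$, we may assume that $t_n\to\infty$. By Lemma \ref{trace} there is $g$ such that $\liminf_n|m_n(-T)|\ge c$ for every $T\ge1$. On the other hand $m_n(-t_n)\to0$, since $\|v_n\|_{L^2}\to0$. We note that
\begin{equation}\label{weq}
w=(1-\psi)u\quad\text{solves}\quad(i\p_t+\Delta_0)w=f=(1-\psi)(Vu+F(u))-[\Delta,\psi]u\,,
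\end{equation}
and that $f\in L^\infty L^1$.

If $|x_n|\to\infty$, then by Lemma \ref{extinct} we may replace $v_n$ by $e^{it\Delta_0}g_n$ and $u$ by $w$. Since $\|\Delta e^{it\Delta_0}g_n\|_{L^\infty}\lesssim h^{\frac12}|t|^{-\frac32}$, we obtain $m_n(-T)\to0$, a contradiction.

If $x_n$ is bounded, we replace $g_n$ by $\beta(h\sqrt{-\Delta})g_n$, with an error $\e$ in $\dot H^1$. By \eqref{locdecay}, $v_n(t)$ is then $O(h^{1-k}\la t/h\ra^{-4})$ in $H^k_{\rm loc}$. Duhamel's formula for $(1-\psi)v_n$ shows that $\gamma_n=\lim_{t\to-\infty}e^{-it\Delta_0}(1-\psi)v_n(t)$ satisfies
$$
\|\la x\ra^2\nabla\gamma_n\|_{L^2}\le C_\e\,,\qquad\|\nabla(v_n(t)-e^{it\Delta_0}\gamma_n)\|_{L^2}\le C_\e h^2t^{-2}\quad\text{for }t\le-1\,.
$$
Thus $\nabla v_n(t)$ is $O(|t|^{-\frac32})$ in $L^\infty+L^2$. As $\nabla(Vu+F(u))$ is bounded in $L^1(I_j;L^1\cap L^2)$, we find $\limsup_n|m_n(-T)|\le C\e+C_\e T^{-\frac12}$. This is again a contradiction.
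\end{proof}

\section{Applications to exterior domains: asymptotic behavior}

We now show that the limits of $u$ at large times are localized solutions. Since $f\in L^\infty L^1$ in \eqref{weq}, $e^{-it\Delta_0}w(t)$ has a weak limit $u_+$ in $H^1$, and
\begin{equation}\label{duh}
\begin{split}
w(t)&=e^{it\Delta_0}u_++i\int_t^\infty e^{i(t-s)\Delta_0}f(s)\,ds\\
&=e^{i(t-t_0)\Delta_0}w(t_0)-i\int_{t_0}^te^{i(t-s)\Delta_0}f(s)\,ds\,.
\end{split}
\end{equation}

Following Enss \cite{Enss}, we use the first formula for outgoing waves and the second for incoming waves. Cover $\{|x|>R\}$ by finitely many narrow cones. For a cone with axis $e$, write $1=m_++m_-$, with $m_\pm(\xi)$ smooth, homogeneous of degree $0$, and supported where $\pm\xi\cdot e\ge-\frac12|\xi|$. With $\chi$ a cutoff to the unit ball, set
$$
\Pi_0=\chi(D/\delta)\,,\qquad\Pi_\pm=m_\pm(D)(1-\Pi_0)\,.
$$
The kernel $K_\pm(s,x,y)$ of $\Pi_\pm e^{\mp is\Delta_0}$ is $O(s^{-\frac32})$, uniformly in $\delta$. For $x$ in the cone, $s\ge0$, and $\xi$ in the support of $m_\pm$, we have $|x\pm2s\xi|\ge4c(|x|+s|\xi|)$. So if $\delta|x|\ge1$, integration by parts gives
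\begin{equation}\label{kernel}
|\p^\alpha K_\pm|\lesssim\delta^{3+|\alpha|}(\delta|x|+\delta^2s)^{-A}\,,\qquad|y|\le2c(|x|+\delta s)\,.
\end{equation}
Let $\kappa_R$ be a cutoff which vanishes for $|y|\le cR$ and equals $1$ for $|y|\ge2cR$.

\begin{lemma}\label{tight}
Let $a_j(R)=\|u\|_{L^4(I_j;L^\infty(|x|>R))}$ and $1<\theta<\frac32$. There is $b\in\ell^4$ such that $a_j(R)\lesssim R^{-\theta}+b_j$ for large $j$ and $R$. Moreover,
\begin{equation}\label{tightness}
\lim_{R\to\infty}\limsup_{t\to\infty}\|\nabla(u(t)-e^{it\Delta_0}u_+)\|_{L^2(|x|>R)}=0\,.
\end{equation}
\end{lemma}

\begin{proof}
If $t_n,|x_n|\to\infty$, a weak limit $U$ of $u(t_n+t,x_n+x)$ is a solution on $\R^3$ with $V=0$. By \eqref{duh}, $\|e^{-it\Delta_0}U(t)\|_{L^\infty}\lesssim t^{-\frac12}$. Thus $U$ scatters to zero, and $U=0$. Together with Proposition \ref{global}, this shows that $a_j(R)\to0$ as $j,R\to\infty$.

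Take $\delta=R^{-2\theta/3}$, and $t_0$ a large integer. Then $|\Pi_0w|\lesssim R^{-\theta}$, and by \eqref{kernel} the same bound holds for the contribution of $(1-\kappa_R)f$ to $\Pi_\pm w$. Up to another $O(R^{-\theta})$, the free terms in \eqref{duh} contribute functions in $L^4(\R;L^\infty)$ that are independent of $R$. For $\kappa_Rf$ we use the Strichartz estimate at nearby times and the dispersive estimate at other times. Since
$$
\|\kappa_Rf\|_{L^1(I_k;L^1\cap H^1)}\lesssim R^{-2}+a_k(cR)^3\,,
$$
we obtain for $j\ge t_0$ and $R$ large
$$
a_j(R)\le CR^{-\theta}+b_j'+\e\sum_{k\ge t_0}\la j-k\ra^{-\frac32}a_k(cR)\,,\qquad b'\in\ell^4\,,
$$
where $\e$ is as small as we wish. Iteration in $R$ gives the first assertion.

For \eqref{tightness} we fix $\delta$, and apply the same decomposition to $\tilde w=w-e^{it\Delta_0}u_+$. We have $\|\nabla\Pi_0\tilde w\|_{L^2}\lesssim\delta$. There is no free term in $\Pi_+\tilde w$. The one in $\Pi_-\tilde w$ tends to $0$ in $H^1$ of the cone, by \eqref{kernel} and density. We split $f(t\pm s)$ using $\kappa_{R+\delta s}$. The inner part contributes $O_\delta(R^{-1})$ by \eqref{kernel}. The outer part is bounded by its $L^1H^1$ norm, which by the first assertion is at most $C_\delta R^{-1}+C\sum_{k\ge t_0}b_k^4$. We let $R\to\infty$, then $t_0\to\infty$ and $\delta\to0$.
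\end{proof}

Let $t_n\to\infty$. Along a subsequence, $u(t_n+t)$ converges weakly in $H^1$, for all $t\in\R$, to a solution $U(t)$ of \eqref{nls}. We claim that
\begin{equation}\label{strong}
u(t_n+t)-e^{i(t_n+t)\Delta_0}u_+\to U(t)\quad\text{in }\dot H^1\,.
\end{equation}
By local smoothing, $u$ is bounded in $L^2(I_j;H^{3/2}_{\rm loc})$. With \eqref{tightness}, this gives \eqref{strong} for almost every $t$, along a further subsequence. The definition of $u_+$ and the decay of free waves in $L^6$ imply that
$$
E(u(t)-e^{it\Delta_0}u_+)\to E(u)-\tfrac12\|\nabla u_+\|^2_{L^2}\,.
$$
This limit therefore equals the conserved quantity $E(U)$. Weak convergence and convergence of the energy now give \eqref{strong} for every $t$.

The next proof combines the double Duhamel argument of \cite{Tao1} with the principle that compact trajectories are analytic in time; see \cite{HR,JL}.

\begin{proposition}\label{loc}
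The solution $U$ is bounded in $H^2$, and is localized on $\R\times\Omega$.
\end{proposition}

\begin{proof}
Call $z\in L^\infty L^2$ \emph{non-radiating} if $e^{-it\Delta}z(t)$ and $e^{-it\Delta_0}(1-\psi)z(t)$ tend weakly to $0$ as $t\to\pm\infty$. By \eqref{tightness}, $\nabla U(t)$ is uniformly tight, so $U$ is non-radiating by linear local decay. So are its time differences, and those time derivatives which lie in $L^\infty L^2$.

Let $z$ be non-radiating, with $(i\p_t+\Delta)z=g$. Taking $R=N|t|/C$ in \eqref{locdecay} gives
$$
\|\la x\ra^{-3}e^{it\Delta}P_{>N}^2\la x\ra^{-3}\|_{L^2\to L^2}\lesssim\la Nt\ra^{-3}\,.
$$
Pairing the Duhamel formula from $-\infty$ with the one from $+\infty$, we obtain
\begin{equation}\label{high}
\|P_{>N}z(t)\|_{L^2}\lesssim\int\la N(t-s)\ra^{-\frac32}\|\la x\ra^3g(s)\|_{L^2}\,ds\,.
\end{equation}
Next, we repeat the decomposition of Lemma \ref{tight}. There are now no free terms, and we use the embedding $H^2\subset L^\infty$ in place of the Strichartz estimate. For $\sigma<1$ and large $R$, the choice $\delta=R^{-\sigma}$ yields
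\begin{multline}\label{ptwise}
\sup_{t,\,|x|>R}|\p_x^\alpha z|\lesssim R^{-\sigma(\frac32+|\alpha|)}\bigl(\|z\|_{L^\infty H^1}+\|g\|_{L^\infty L^1}\bigr)\\
+\|\p_x^\alpha(\kappa_Rg)\|_{L^\infty(L^1\cap H^2)}\,.
\end{multline}

\emph{The $H^2$ bound.} By Proposition \ref{global} and Lemma \ref{tight}, $\|\la x\ra^3(|V|+|U(t)|^4)\|_{L^\infty}$ is the sum of a bounded function of $t$ and one with arbitrarily small integral over each unit interval. Let $z$ be a difference quotient of $U$ in $t$. For large $N$, \eqref{high} then gives $\|P_{>N}z\|_{L^\infty L^2}\le\frac12\|z\|_{L^\infty L^2}$, while $\|P_{\le N}z\|_{L^\infty L^2}\lesssim N$. Hence $\p_tU\in L^\infty L^2$. Since $\Re\la-\Delta U,F(U)\ra\ge0$, the equation gives $U\in L^\infty H^2$.

It follows that $a(R)=\sup_{t,|x|>R}|U|$ tends to $0$. By \eqref{ptwise}, $a(R)\lesssim R^{-\theta}+a(cR)^3$, so $a(R)\lesssim R^{-\theta}$ for all $\theta<\frac32$.

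\emph{Analyticity.} Define
\begin{align*}
\|z\|_X&=\sup_t\bigl(\|z\|_{H^2}+\|\p_tz\|_{L^2}+\|\la x\ra z\|_{L^\infty}\bigr)\,,\\
\|g\|_Y&=\sup_t\bigl(\|\la x\ra^3g\|_{H^2}+\|\la x\ra^3\p_tg\|_{L^2}\bigr)\,.
\end{align*}
Then $U\in X$, $\|Vz\|_Y\lesssim\|z\|_X$, and $\|z_1\cdots z_5\|_Y\lesssim\prod\|z_i\|_X$. For non-radiating $z\in X$ and every $\e>0$,
\begin{equation}\label{XY}
\|z\|_X\le\e\|g\|_Y+C_\e\bigl(\|z\|_{L^\infty L^2}+\|g\|_{L^\infty L^2}\bigr)\,.
\end{equation}
Indeed, \eqref{high} bounds $P_{>N}\p_tz$ by $CN^{-1}\|g\|_Y$, and the equation then controls $P_{\le N}\p_tz$ and the $H^2$ norm. To bound $\la x\ra z$ we use \eqref{ptwise} for $|x|>R_0$ and the $H^2$ norm for $|x|\le R_0$, choosing first $R_0$ and then $N$ large.

Applying \eqref{XY} to difference quotients shows inductively that $x_k=\|\p_t^kU\|_X/k!$ is finite. Applying it to $\p_t^kU$, and absorbing the terms linear in $x_k$, gives
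$$
x_k\le C(x_{k-1}+S_k+S_{k-1})\,,\qquad S_k=\sum_{k_1+\dots+k_5=k,\ k_i<k}x_{k_1}\cdots x_{k_5}\,.
$$
Thus $\sum_{k\ge1}x_k\tau^k$ is majorized by the analytic solution, vanishing at $\tau=0$, of $x=C'\bigl(\tau(1+x)+(1+\tau)x^2(1+x)^3\bigr)$. So $U$ extends to a strip as a bounded holomorphic function of $t$.

\emph{Decay.} By elliptic regularity all derivatives of $U$ are bounded for large $|x|$. We show that, for all $\alpha$ and $\e>0$,
$$
|\p_x^\alpha U|\lesssim|x|^{-\frac32-\min(|\alpha|,k)+\e}\,.
$$
For $k=0$ this follows by interpolation. If it holds for $k$, then the last term of \eqref{ptwise} is $O(R^{-\frac92-\min(|\alpha|,k)+\e})$, so it holds for $k+1$. The equation now gives \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\G$ be as in Theorem \ref{rellich}, and $V\in\G$. Let $\Sigma$ be the set of all $U(0)$ obtained as above. By \eqref{strong}, $\Sigma$ is compact in $\dot H^1$ and attracts $u(t)-e^{it\Delta_0}u_+$, and its elements have the stated energy.

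By Proposition \ref{loc} and Theorem \ref{rellich}, $U$ is one-sided and $|U|$ is independent of $t$. Thus $U(t)=e^{-itH}U(0)$, where $H=-\Delta+V+|U|^4$ with Dirichlet conditions. One-sidedness means that $\gamma(H)U(0)=0$ for all $\gamma\in C_c^\infty(0,\infty)$. The potential of $H$ is $O(\la x\ra^{-5})$, so its negative spectrum is finite. Hence
$$
U=\sum_{j=1}^Je^{-iE_jt}\phi_j\,,\qquad H\phi_j=E_j\phi_j\,,\quad\phi_j\ne0\,,\quad E_1<\dots<E_J\le0\,.
$$
If $J\ge2$, the coefficient $\phi_1\bar\phi_J$ of the highest frequency in $|U|^2$ must vanish, which contradicts unique continuation for eigenfunctions. So $J\le1$, and $U(0)$ solves \eqref{sw}.

Finally, if $-\Delta+V\ge0$, then pairing \eqref{sw} with $Q$ shows that $Q=0$. By Hardy's inequality this applies when $V\ge-\frac14|x|^{-2}$.
\end{proof}

\end{document}
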